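\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
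\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hilb}{\operatorname{Hilb}}

\title[Galois sections over function fields]{Galois sections over function fields with an uncountable field of constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be the function field of a variety of dimension at least $2$ over an uncountable algebraically closed field, and let $K/L$ be any extension. We show that every section of the map of abelian pro-$\ell$ Galois groups which respects commuting pairs is induced by a place of $K$ with values in the perfect closure of $L$. This proves the minimalistic section conjecture of Bogomolov, Rovinsky and Tschinkel over uncountable fields, and in particular over $\C$. It also yields the birational section conjecture over every finitely generated extension of transcendence degree at least $2$ of an uncountable field, such as $\C(s,t)$.

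Both results follow from a classification of the retractions $K^\times\to L^\times/L^{\times\ell}$ that respect the Steinberg relation.
\end{abstract}

\maketitle

\section{Introduction}

A guiding problem of anabelian geometry is to decide when rational points can be read off from Galois groups. Let $X$ be a smooth variety over a field $L$, with function field $K$. Each $L$-point of $X$ gives rise to sections of the restriction map $G_K\to G_L$ of absolute Galois groups. The birational section conjecture, which goes back to Grothendieck, predicts that over suitable fields every section arises from a point. The model result is due to Koenigsmann.

\begin{fact}[\cite{Koe}]\label{fact:koe}
Let $X$ be a smooth projective geometrically connected curve over a $p$-adic field $L$. Then the image of every section of $G_{L(X)}\to G_L$ lies in a decomposition group of an $L$-point of $X$.
\end{fact}

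Pop \cite{Pop10} showed that a small metabelian quotient of the Galois groups is enough for this. Both proofs depend on the henselian valuation of $L$, and less is known when $L$ has no distinguished valuation. For instance, Bresciani's theorem \cite{Bre} over finitely generated fields of characteristic $0$ applies to sections that lift after a variable is adjoined to $L$.

Bogomolov, Rovinsky and Tschinkel \cite{BRT} proposed a geometric form of the conjecture, which uses very little of the Galois group. Let $\ell$ be a prime, and let $\Lambda$ be $\Z_\ell$ or $\Z/\ell^m$. For a field $F$ containing an algebraically closed field of characteristic different from $\ell$, put
\[
\cG_F:=\Hom(F^\times,\Lambda),
\]
with the topology of pointwise convergence. By Kummer theory, for $\Lambda=\Z_\ell$ this is the maximal abelian pro-$\ell$ quotient of $G_F$. A pair $\sigma,\tau\in\cG_F$ is \emph{alternating} if
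\[
\sigma(x)\tau(1-x)=\sigma(1-x)\tau(x)\qquad\text{for all }x\in F\setminus\{0,1\}.
\]
For $\Lambda=\Z_\ell$, these are the pairs that lift to commuting elements of the maximal abelian-by-central pro-$\ell$ quotient of $G_F$; see \cite{BT02,Top17}. In these terms the conjecture reads as follows.

\begin{conj}[\cite{BRT}]\label{conj}
Let $k$ be an algebraically closed field of characteristic different from $\ell$, and let $\Lambda=\Z_\ell$. Let $X\to Y$ be a fibration of projective varieties over $k$ with $\dim Y\ge2$. Suppose that $\cG_{k(X)}\to\cG_{k(Y)}$ has a continuous section which takes alternating pairs to alternating pairs. Then $X\to Y$ has a rational section after a finite purely inseparable extension of $k(Y)$.
\end{conj}

The corresponding problem for \emph{isomorphisms} is Bogomolov's program. It was carried out over $\overline{\mathbb F}_p$ in \cite{BT08,Pop12}, and a mod-$\ell$ reconstruction theorem over arbitrary algebraically closed fields appears in the recent preprint \cite{OAI}. These results start from a bijection. A section, on the other hand, is dual to a homomorphism from $k(X)^\times$ to the $\ell$-adic completion of $k(Y)^\times$ with a very large kernel. The results of \cite{BRT} produce valuations in the special situation where this homomorphism takes values in the subgroup $k(Y)^\times/k^\times$ of the completion. We are not aware of a field $k$ for which Conjecture \ref{conj} was known.

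We prove the conjecture for every uncountable $k$, in a stronger form. Call a valuation $v$ of an extension $K$ of $L$ \emph{$L$-rational} if it is trivial on $L$ and its residue field is purely inseparable over $L$. We write $\bar u$ for the residue of a unit $u$.

\begin{thm}[Theorem \ref{thm:abelian}]\label{intro:abelian}
Let $k$ be an uncountable algebraically closed field of characteristic different from $\ell$. Let $L/k$ be finitely generated of transcendence degree at least $2$, and let $K/L$ be any extension. Let $\xi:\cG_L\to\cG_K$ be a continuous section of the restriction map which takes alternating pairs to alternating pairs. Then there is a unique $L$-rational valuation $v$ of $K$ such that $\xi(\sigma)(u)=\sigma(\bar u)$ for all $\sigma\in\cG_L$ and all $v$-units $u$.
\end{thm}

Uncountability is needed in our proof. We do not settle Conjecture \ref{conj} for countable $k$, and in particular not for $k=\overline{\mathbb F}_p$; see Remark \ref{rem:countable}.

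The heart of the paper is the following statement about homomorphisms. A \emph{Steinberg retraction} is a homomorphism $\theta:K^\times\to L^\times/L^{\times n}$ which extends the quotient map on $L^\times$, and for which the tame symbols of $\theta(x)$ and $\theta(1-x)$ are always trivial (Definition \ref{def:retraction}).

\begin{thm}[Theorem \ref{thm:main}]\label{intro:main}
Let $k$, $L$ and $K$ be as in Theorem \ref{intro:abelian}, and let $n>1$ be a power of $\ell$. For every Steinberg retraction $\theta:K^\times\to L^\times/L^{\times n}$ there is a unique $L$-rational valuation of $K$ such that $\theta(u)=\bar u$ for all units $u$.
\end{thm}

The method has a parallel in model theory. Alouf, Fornasiero and Kaplan \cite[Section 3]{AFK} prove that certain homomorphisms with pointwise algebraic values are definable, in three steps. Saturation encloses the graph of the homomorphism in a single definable set. This set is then chosen to be minimal. Finally, the identity satisfied by the homomorphism passes to the minimal set and forces it to be single-valued, up to torsion.

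We apply a similar scheme to the map $c\mapsto\theta(x-c)$, where $x\in K$ is fixed and $c$ runs over a linear system in $L$. Uncountability of $k$ replaces saturation, and the Steinberg relation replaces additivity. Unless the map is constant on a dense set, the minimal enclosing family produces an algebraic function $t$, which turns out to be single-valued and is the residue of $x$. The use of uncountability to put many divisors into one algebraic family is standard; see for example \cite[Theorem 1.4]{BPS} and \cite[Section 5]{KLOS}.

Our second main result concerns full Galois groups. Here the constants need not be algebraically closed.

\begin{thm}[Theorem \ref{thm:full}]\label{intro:full}
Let $L$ be a finitely generated extension of transcendence degree at least $2$ of an uncountable field, and let $K/L$ be any extension. Then the image of every continuous section of $G_K\to G_L$ lies in a decomposition group of an $L$-rational valuation of $K$.
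\end{thm}

Thus Fact \ref{fact:koe} holds verbatim over $\C(s,t)$. Moreover, a smooth proper variety $X$ over $L=\C(s,t)$ has a rational point if and only if $G_{L(X)}\to G_L$ splits (Corollary \ref{cor:points}). The bound $2$ on the transcendence degree is optimal, see Example \ref{ex:curve}.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects what we need about varieties, tame symbols and hyperplane sections. Section \ref{sec:env} contains the argument with minimal envelopes. We deduce Theorem \ref{intro:main} in Section \ref{sec:main}, and Theorems \ref{intro:abelian} and \ref{intro:full} in Section \ref{sec:galois}.

\section{Preliminaries}\label{sec:prelim}

Until the end of Section \ref{sec:main} we use the following notation.
\begin{itemize}
\item $k$ is an algebraically closed field of characteristic exponent $p$, $\ell\neq p$ is a prime, and $n>1$ is a power of $\ell$.
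\item $L/k$ is finitely generated of transcendence degree $d\ge2$, and $K/L$ is an arbitrary extension.
\item $Y$ is a normal projective model of $L$, and $U\subseteq Y$ is a smooth affine dense open subset.
\item $V\subseteq k[U]$ is a finite-dimensional $k$-subspace which contains $1$ and generates $k[U]$. We regard $V$ as an affine space over $k$.
\end{itemize}
For a field $F$ we write $\bar F$ for its algebraic closure, $F^i$ for its perfect closure, and $F^\times/n$ for $F^\times/F^{\times n}$. If $F\supseteq k$, then $F^\times/n=(F^i)^\times/n$, because $p$ is invertible modulo $n$. We identify these two groups, and often denote an element and its class by the same symbol. Elements of $k^\times$ are $n$-th powers, so signs can be ignored in $F^\times/n$.

\subsection{Varieties}
Varieties over $k$ are integral. A property holds for \emph{general} points if it holds for all closed points of some dense open subset.

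\begin{obs}\label{obs:flat}
Let $f:Z\to W$ be a dominant morphism of varieties.
\begin{enumerate}
\item The preimage of a dense subset of $W$ is dense in $Z$.
\item Only finitely many prime divisors of $Z$ have an image of codimension at least $2$ in $W$.
\end{enumerate}
\end{obs}

\begin{proof}
On some dense open $Z'\subseteq Z$ the map $f$ is flat, hence open with fibers of pure dimension $\dim Z-\dim W$. This gives (1). It also gives (2), since all but finitely many prime divisors meet $Z'$.
\end{proof}

\begin{fact}[Bertini, {\cite[Th\'eor\`eme 6.3]{Jou}}]\label{fact:bertini}
Let $f:Z\to\A^N$ be a morphism from a variety, and let $H$ be a general affine hyperplane.
\begin{enumerate}
\item If $f$ is not constant, then $f^{-1}(H)$ is nonempty and of pure codimension $1$.
\item If $Z$ is smooth and $f$ is unramified, then the scheme $f^{-1}(H)$ is smooth.
\item If the image of $f$ has dimension at least $2$, then $f^{-1}(H)$ is irreducible.
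\end{enumerate}
\end{fact}

\subsection{Tame symbols}
Let $D$ be a prime divisor of $Y$. A class $g\in L^\times/n$ has an order $\ord_Dg\in\Z/n$. If this order is $0$, then $g$ is represented by a unit at $D$, and has a well-defined restriction $g|_D\in k(D)^\times/n$. The \emph{tame symbol} of $g,h\in L^\times/n$ is
\[
\partial_D(g,h):=\bigl(h^{\ord_Dg}/g^{\ord_Dh}\bigr)\big|_D\in k(D)^\times/n .
\]

\begin{fact}\label{fact:finite}
Let $U'\subseteq Y$ be a smooth dense open subset. Only finitely many classes in $L^\times/\ell$ have order $0$ along all prime divisors that meet $U'$.
\end{fact}

Indeed, these classes come from $H^1_{\text{\'et}}(U',\mu_\ell)$, which is finite by \cite{Del}.

\begin{defn}\label{def:retraction}
A \emph{Steinberg retraction modulo $n$} is a homomorphism $\theta:K^\times\to L^\times/n$ such that:
\begin{enumerate}
\item $\theta$ restricts to the quotient map on $L^\times$;
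\item $\partial_D(\theta(x),\theta(1-x))=1$ for all $x\in K\setminus\{0,1\}$ and all prime divisors $D$ of $Y$.
\end{enumerate}
\end{defn}

\begin{rem}\label{rem:perfect}
A Steinberg retraction extends uniquely to $(K^i)^\times$. The extension is again a Steinberg retraction, because $(1-x)^p=1-x^p$, and it sends each element of $(L^i)^\times$ to its own class. Valuations also extend uniquely to $K^i$. We may therefore assume that $K$ is perfect whenever this is convenient. In that case $L^i\subseteq K$, and an $L$-rational valuation has residue field exactly $L^i$.
\end{rem}

Condition (2) will be used only through the next lemma.

\begin{lem}\label{lem:three}
Let $\theta$ be a Steinberg retraction modulo $n$, and let $z_1,z_2,z_3\in K^\times$ satisfy $z_1+z_2+z_3=0$. Suppose that $\ord_D\theta(z_1)$ is invertible in $\Z/n$ and that $\ord_D\theta(z_2)=\ord_D\theta(z_3)=0$. Then $\theta(z_2)|_D=\theta(z_3)|_D$.
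\end{lem}

\begin{proof}
Let $x=-z_1/z_3$, so that $1-x=-z_2/z_3$. The tame symbol of $\theta(x)$ and $\theta(1-x)$ is $\theta(z_2/z_3)|_D$ raised to the invertible power $\ord_D\theta(z_1)$.
\end{proof}

\subsection{Hyperplane sections of a graph}
For $t\in\bar L$, let $\Sigma_t\subseteq U\times\A^1$ be the graph of the algebraic function $t$. It is the irreducible hypersurface with function field $L(t)$ whose last coordinate is $t$. Every irreducible hypersurface that dominates $U$ has this form. For $c\in V$, the closed subset $\{t=c\}$ of $\Sigma_t$ lies on the graph of $c$, so the projection identifies it with a closed subset of $U$. Let $D_{t,c}$ be the closure of this subset in $Y$.

\begin{lem}\label{lem:section}
Let $t\in\bar L$ and $u\in L^i(t)^\times$.
\begin{enumerate}
\item For general $c\in V$, the set $D_{t,c}$ is a prime divisor, $\{t=c\}$ meets any prescribed dense open subset of $\Sigma_t$, and $t-c$ is a uniformizer of $\Sigma_t$ along $\{t=c\}$. In particular, $u$ is a unit there, and has a residue $u|_{t=c}\in k(D_{t,c})^i$.
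\item If $t\in L^i$, then for general $c$ the class of $t-c$ has invertible order along $D_{t,c}$.
\item If $u|_{t=c}$ is an $n$-th power for a dense set of $c\in V$, then $u$ is an $n$-th power in $L^i(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
The functions in $V$, together with $t$, embed $\Sigma_t$ in an affine space. The sets $\{t=c\}$ for general $c$ are general hyperplane sections. So (1) follows from Fact \ref{fact:bertini}, applied to $\Sigma_t$ and to a smooth open subset. In (2) the extension $L(t)/L$ is purely inseparable, so its ramification indices are powers of $p$, and the claim follows from (1).

For (3), replace $u$ by a $p$-power to assume $u\in L(t)$. Suppose that $u$ is not an $n$-th power. Then $u=u_0^{\ell^j}$, where $\ell^j<n$ and $u_0$ is not an $\ell$-th power in $L(t)$. Over an open subset of $\Sigma_t$ on which $u_0$ is invertible, the equation $z^\ell=u_0$ defines an irreducible \'etale cover. For general $c$ the preimage of $\{t=c\}$ in this cover is irreducible, by Fact \ref{fact:bertini}(3). Hence $u_0|_{t=c}$ is not an $\ell$-th power. Since roots of unity are $\ell$-th powers, $u|_{t=c}$ is not an $n$-th power.
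\end{proof}

Note that if $u\in L^\times$, then $u|_{t=c}$ is just the restriction of $u$ to $D_{t,c}$. The next lemma is our criterion for an algebraic function to be single-valued.

\begin{lem}\label{lem:single}
Let $t\in\bar L$. Suppose that for every $c\in V\setminus\{t\}$, the class of $t-c$ in $L^i(t)^\times/\ell$ lies in the image of $L^\times/\ell$. Then $t\in L^i$.
\end{lem}

\begin{proof}
Otherwise $t$ has a conjugate $t'\ne t$ over $L$. Let $L'=L(t,t')$. For $c\in V$ write $t-c=gh^\ell$ with $g\in L^\times$ and $h\in L^i(t)$. Applying an automorphism of $\bar L/L$ that sends $t$ to $t'$, we see that $(t-c)/(t'-c)$ is an $\ell$-th power in $(L')^i$, and hence in $L'$.

Over some dense open $\Sigma'\subseteq\Sigma_t$, the normalization of $\Sigma_t$ in $L'$ is a purely inseparable cover of an \'etale cover, and $t-t'$ is invertible on it. Take $c$ general, so that $\{t=c\}$ meets $\Sigma'$ and has $t-c$ as a uniformizer. Along a prime divisor of the normalization above $\{t=c\}$, the order of $t-c$ is a power of $p$, while $t'-c=(t-c)-(t-t')$ is a unit. So $(t-c)/(t'-c)$ is not an $\ell$-th power in $L'$, a contradiction.
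\end{proof}

\section{Minimal envelopes}\label{sec:env}

In this section $k$ is uncountable, $K$ is perfect, and $\theta$ is a Steinberg retraction modulo $\ell$. Fix $x\in K\setminus L^i$. Our aim is to determine $\theta(x-a)$ for all $a\in L^i$.

For $c\in V$, let $E_c\subseteq Y$ be the union of the finitely many prime divisors $D$ with $\ord_D\theta(x-c)\neq0$. We give $E_c$ its reduced structure and view it as a point of the Hilbert scheme $\Hilb(Y)$; it may be empty. Recall that $\Hilb(Y)$ is a countable disjoint union of projective schemes and carries a flat universal family \cite[Theorem I.1.4]{Kol}. A priori the map $c\mapsto E_c$ is just a map of sets.

\begin{defn}
An \emph{envelope} for $x$ is a closed subset $W\subseteq V\times\Hilb(Y)$ of finite type such that $\{c\in V:(c,E_c)\in W\}$ is dense in $V$.
\end{defn}

\begin{lem}\label{lem:minimal}
There is an irreducible envelope $W$ with the following property. For every dense open $W'\subseteq W$, the set $\{c\in V:(c,E_c)\in W'\}$ is dense in $V$.
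\end{lem}

\begin{proof}
Since $k$ is uncountable, $V$ is not a countable union of non-dense subsets. So $V\times H$ is an envelope for one of the countably many projective pieces $H$ of $\Hilb(Y)$. By noetherianity there is an envelope $W$ which is minimal under inclusion. If a finite union of closed sets is an envelope, then so is one of them; hence $W$ is irreducible. By minimality $W\setminus W'$ is not an envelope, which gives the last assertion.
\end{proof}

Fix such a $W$, with its reduced structure. Write $c_w$ for the first coordinate of $w\in W$, and let $W_0\subseteq W$ be the set of points of the form $(c,E_c)$. By the lemma, $W_0$ is dense in $W$ and $W\to V$ is dominant. Moreover, we may impose finitely many general conditions on $w\in W_0$, or on $c_w$, and still have a set which is dense in $W$ and has dense image in $V$.

Let $\cD\subseteq W\times Y$ be the support of the pullback of the universal family. Its fiber over $w\in W_0$ is $E_{c_w}$. By flatness, every irreducible component of $\cD$ dominates $W$. As the fibers over $W_0$ have pure dimension $d-1$, every component has dimension $\dim W+d-1$.

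\begin{lem}\label{lem:dichotomy}
At least one of the following holds.
\begin{enumerate}
\item There is $g\in L^\times/\ell$ such that $\theta(x-c)=g$ for a dense set of $c\in V$.
\item There is $t\in\bar L$ such that $D_{t,c}\subseteq E_c$ for a dense set of $c\in V$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that no component of $\cD$ dominates $Y$. Then some smooth dense open subset of $Y$ is disjoint from $E_{c_w}$ for all $w\in W_0$. By Fact \ref{fact:finite}, $\theta(x-c_w)$ takes only finitely many values as $w$ runs over $W_0$. One of them is taken on a dense subset of $V$, so (1) holds.

Now suppose that some component of $\cD$ dominates $Y$. By Observation \ref{obs:flat}(1), the union of the sets $E_{c_w}$, $w\in W_0$, is dense in $Y$. Hence there are infinitely many prime divisors $D$ such that $D\subseteq E_{c_D}$ for some $c_D\in V$. After discarding finitely many of them, we may assume that each $D$ meets $U$ and that $W\times D\not\subseteq\cD$. Let $D^\circ$ be the smooth locus of $D\cap U$. It has dimension $d-1\ge1$.

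\medskip\noindent\emph{Step 1. Fix $D$. For general $w\in W_0$ and $c=c_w$, the set $\{y\in D^\circ:c(y)=c_D(y)\}$ is nonempty and contained in $E_c$.}

For general $w\in W_0$ we have $D\not\subseteq E_c$. Also, by Fact \ref{fact:bertini}, the function $c-c_D$ has a nonempty reduced zero divisor on $D^\circ$. Applying Lemma \ref{lem:three} to
\[
(x-c_D)+(c-x)+(c_D-c)=0
\]
along $D$ gives
\[
\theta(x-c)|_D=(c-c_D)|_D\quad\text{in }k(D)^\times/\ell .
\]
Let $\eta$ be a generic point of the zero divisor. The right-hand side has order $1$ at $\eta$. The local ring $\cO_{U,\eta}$ is a unique factorization domain. So if $\eta\notin E_c$, then $\theta(x-c)$ is represented by a unit of this ring, and the left-hand side has order $0$ at $\eta$. Hence $\eta\in E_c$, as required.

\medskip\noindent\emph{Step 2. Each $D$ gives a prime divisor $\cH_D$ in a component of $\cD$, and distinct $D$ give distinct $\cH_D$.}

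Consider the hypersurface
\[
\{(w,y)\in W\times D^\circ: c_w(y)=c_D(y)\}.
\]
By Step 1 it dominates $W$. Let $\cH_D$ be a component that dominates $W$; it has dimension $\dim W+d-2$. The points of $\cH_D$ over general points of $W_0$ are dense in $\cH_D$, by Observation \ref{obs:flat}(1). These points lie in $\cD$ by Step 1. So $\cH_D$ is contained in a component of $\cD$, in which it has codimension $1$.

Moreover, $\cH_D$ dominates $D$. Otherwise, by dimension, $\cH_D=W\times D'$ for some nonempty $D'\subseteq D^\circ$. Then for $y\in D'$ the function $c\mapsto c(y)$ would be constant on a dense subset of $V$, which is absurd because $1\in V$. In particular, $\cH_D$ determines $D$.

\medskip\noindent\emph{Step 3. Construction of $t$.}

Some irreducible component $\cD_1$ of $\cD\cap(W\times U)$ contains infinitely many of the $\cH_D$. By Step 2, $\cD_1$ dominates $U$. Define
\[
\rho:\cD_1\to U\times\A^1,\qquad \rho(w,y)=(y,c_w(y)).
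\]
This map sends $\cH_D$ into the graph of $c_D|_{D^\circ}$, which has codimension $2$. By Observation \ref{obs:flat}(2), $\rho$ is not dominant. The closure of its image is therefore an irreducible hypersurface dominating $U$, that is, it is $\Sigma_t$ for some $t\in\bar L$.

For general $w\in W_0$ and $c=c_w$, the fiber of $\cD_1$ over $w$ has dimension $d-1$ and is contained in $E_c$. It is also contained in $D_{t,c}$, because $\rho$ maps it into $\{t=c\}\subseteq\Sigma_t$. Since $D_{t,c}$ is a prime divisor for general $c$, we obtain $D_{t,c}\subseteq E_c$. So (2) holds.
\end{proof}

We now pass from a dense set of $c\in V$ to all elements of $L^i$.

\begin{prop}\label{prop:value}
At least one of the following holds.
\begin{enumerate}
\item $\theta(x-a)=\theta(x)$ for all $a\in L^i$.
\item There is $t\in L^i$ such that $\theta(x-a)=t-a$ for all $a\in L^i\setminus\{t\}$.
\end{enumerate}
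\end{prop}

\begin{proof}
Suppose that Lemma \ref{lem:dichotomy}(1) holds, and let $a\in L^i$. Take $c$ general among those with $\theta(x-c)=g$. Along $D_{a,c}$, the class of $a-c$ has nonzero order by Lemma \ref{lem:section}(2), while the fixed classes $\theta(x-a)$ and $g$ have order $0$. Applying Lemma \ref{lem:three} to
\[
(a-c)+(x-a)+(c-x)=0
\]
shows that $\theta(x-a)$ and $g$ have the same restriction to $D_{a,c}$. This holds for a dense set of $c$, so $\theta(x-a)=g$ by Lemma \ref{lem:section}(3). Taking $a=0$ gives $g=\theta(x)$, and (1) follows.

Suppose that Lemma \ref{lem:dichotomy}(2) holds, and let $a\in L^i\setminus\{t\}$. Take $c$ general among those with $D_{t,c}\subseteq E_c$. Along $D_{t,c}$, the class $\theta(x-c)$ has nonzero order and $\theta(x-a)$ has order $0$. The function $c-a$ is a unit along $D_{t,c}$, with residue $(t-a)|_{t=c}$. Applying Lemma \ref{lem:three} to
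\[
(x-c)+(a-x)+(c-a)=0
\]
gives $\theta(x-a)|_{D_{t,c}}=(t-a)|_{t=c}$. By Lemma \ref{lem:section}(3),
\[
\theta(x-a)=t-a\quad\text{in }L^i(t)^\times/\ell .
\]
The left-hand side comes from $L^\times/\ell$. So $t\in L^i$ by Lemma \ref{lem:single}, and (2) follows.
\end{proof}

\section{Proof of Theorem \ref{intro:main}}\label{sec:main}

\begin{thm}\label{thm:main}
Suppose that $k$ is uncountable, and let $\theta:K^\times\to L^\times/n$ be a Steinberg retraction. Then there is a unique $L$-rational valuation $v$ of $K$ such that $\theta(u)=\bar u$ for all $u\in\cO_v^\times$.
\end{thm}

\begin{proof}
By Remark \ref{rem:perfect} we may assume that $K$ is perfect. The reduction $\theta_\ell$ of $\theta$ modulo $\ell$ is a Steinberg retraction modulo $\ell$. Define
\[
\fm:=\{z\in K:\ 1-bz\ne0\text{ and }\theta_\ell(1-bz)=1\text{ for all }b\in L^i\}.
\]
Then $L^i\fm=\fm$ and $\fm\cap L^i=\{0\}$. Also,
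\begin{equation}\label{eq:m}
\theta_\ell(z-a)=a\qquad\text{for all }z\in\fm\text{ and }a\in(L^i)^\times .
\end{equation}
Let $x\in K\setminus L^i$. In case (1) of Proposition \ref{prop:value} we have $1/x\in\fm$, and in case (2) we have $x-t\in\fm$. Hence
\begin{equation}\label{eq:total}
\text{every }x\in K\text{ satisfies }x\in L^i+\fm\text{ or }1/x\in\fm .
\end{equation}

We show that $\fm$ is closed under addition. Let $x,y\in\fm$. Since $L^i\fm=\fm$, it is enough to show that $1-x-y\neq0$ and $\theta_\ell(1-x-y)=1$. For general $c\in V$, consider the identity
\[
(y-c)+\bigl(x-(1-c)\bigr)+(1-x-y)=0 .
\]
By \eqref{eq:m}, the first two terms are sent by $\theta_\ell$ to $c$ and $1-c$. Along $D_{0,c}$ these have orders $1$ and $0$, respectively. In particular they differ, so $1-x-y\neq0$. By Lemma \ref{lem:three},
\[
\theta_\ell(1-x-y)|_{D_{0,c}}=(1-c)|_{D_{0,c}}=1
\]
for general $c$. Lemma \ref{lem:section}(3) now gives $\theta_\ell(1-x-y)=1$.

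Next we show that $\fm$ is closed under multiplication. For $x,y\in\fm$ and $b\in L^i$ we have
\[
1-\frac{bx}{1-y}=\frac{1-(y+bx)}{1-y},
\]
and $y+bx\in\fm$. So $x/(1-y)\in\fm$ for all $x,y\in\fm$. In particular $y':=y/(1+y)\in\fm$, and then $x+xy=x/(1-y')\in\fm$. Hence $xy\in\fm$.

It follows that $\cO:=L^i+\fm$ is a ring, that $\fm$ is an ideal of $\cO$, and that $\cO/\fm=L^i$. By \eqref{eq:total}, $\cO$ is a valuation ring of $K$. Let $v$ be the corresponding valuation, which is $L$-rational.

Let $z\in\fm$ and let $c\in V$ be general. By \eqref{eq:m}, the order of $\theta(z-c)$ along $D_{0,c}$ is $1$ modulo $\ell$, so it is invertible in $\Z/n$. Applying Lemma \ref{lem:three} to $\theta$ and the identity $(z-c)+(1-z)+(c-1)=0$ gives $\theta(1-z)|_{D_{0,c}}=1$. So $\theta(1-z)=1$ by Lemma \ref{lem:section}(3). Every unit $u$ has the form $\bar u(1-z)$ with $z\in\fm$, and therefore $\theta(u)=\bar u$.

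Finally, let $v'$ be another valuation with the stated properties, and let $\fm'$ be its maximal ideal. Then $\fm'\subseteq\fm$ by the definition of $\fm$, so $\cO_{v'}=L^i+\fm'\subseteq\cO$. An inclusion of valuation rings reverses the inclusion of their maximal ideals. Hence $\fm'=\fm$ and $\cO_{v'}=\cO$.
\end{proof}

\begin{rem}
The converse also holds. Let $v$ be an $L$-rational valuation of $K$, and let $\theta:K^\times\to L^\times/n$ be any homomorphism with $\theta(u)=\bar u$ for all units. If $x$ and $1-x$ are both units, then $\theta(x)=\bar x$ and $\theta(1-x)=1-\bar x$. Otherwise, one of $\theta(x)$, $\theta(1-x)$ and $\theta(x)/\theta(1-x)$ is trivial. In each case the tame symbols vanish. So Theorem \ref{thm:main} describes all Steinberg retractions.
\end{rem}

\begin{rem}\label{rem:countable}
Uncountability was used once, to produce an envelope in Lemma \ref{lem:minimal}. Thus, over a countable algebraically closed field, Theorem \ref{thm:main} holds for those $\theta$ such that every $x\in K^i\setminus L^i$ has an envelope with respect to $\theta_\ell$. We do not know whether this condition is automatic. In the model-theoretic setting, the corresponding saturation hypothesis cannot be dropped \cite[Example 3.3]{AFK}.
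\end{rem}

\begin{question}
Does Theorem \ref{thm:main} hold for $k=\overline{\mathbb F}_p$ or $k=\overline{\Q}$?
\end{question}

\section{Galois sections}\label{sec:galois}

We first treat abelian sections. The passage from alternating pairs to tame symbols follows \cite{BT02,BT08}. Every $\sigma\in\cG_L$ extends uniquely to $(L^i)^\times$, and we use the same letter for the extension.

\begin{thm}\label{thm:abelian}
Let $k$ be an uncountable algebraically closed field of characteristic different from $\ell$, and let $\Lambda$ be $\Z_\ell$ or $\Z/\ell^m$. Let $L/k$ be finitely generated of transcendence degree at least $2$, and let $K/L$ be any extension. Let $\xi:\cG_L\to\cG_K$ be a continuous homomorphism which is a section of the restriction map and takes alternating pairs to alternating pairs. Then there is a unique $L$-rational valuation $v$ of $K$ such that $\xi(\sigma)(u)=\sigma(\bar u)$ for all $\sigma\in\cG_L$ and $u\in\cO_v^\times$.
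\end{thm}

\begin{proof}
Let $n>1$ be such that $\Z/n$ is a quotient of $\Lambda$, and let $Y$ be a normal projective model of $L$. The group $L^\times/k^\times$ embeds in the divisor group of $Y$, so it is free, and $k^\times$ is divisible. Hence $\cG_L$ is a product of copies of $\Lambda$, and $L^\times/n$ is the group of continuous homomorphisms $\cG_L\to\Z/n$. We can therefore define a homomorphism $\theta_n:K^\times\to L^\times/n$ by
\[
\sigma(\theta_n(x))\equiv\xi(\sigma)(x)\pmod n\qquad\text{for all }\sigma\in\cG_L .
\]
Since $\xi$ is a section, $\theta_n$ extends the quotient map on $L^\times$.

Let $D$ be a prime divisor of $Y$ with uniformizer $\varpi$, and let $\chi\in\Hom(k(D)^\times,\Lambda)$. Define $\sigma,\tau\in\cG_L$ by
\[
\sigma(a)=\ord_Da,\qquad \tau(a)=\chi\bigl((a\varpi^{-\ord_Da})|_D\bigr).
\]
For $a,b\in L^\times$ we have
\begin{equation}\label{eq:tame}
\sigma(a)\tau(b)-\sigma(b)\tau(a)=\chi\Bigl(\bigl(b^{\ord_Da}/a^{\ord_Db}\bigr)\big|_D\Bigr).
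\end{equation}
When $b=1-a$, the argument of $\chi$ is $\pm1$. So $(\sigma,\tau)$ is alternating, and hence so is $(\xi(\sigma),\xi(\tau))$. Applying \eqref{eq:tame} to representatives of $\theta_n(x)$ and $\theta_n(1-x)$, we get
\[
\chi\bigl(\partial_D(\theta_n(x),\theta_n(1-x))\bigr)\equiv0\pmod n .
\]
The group $k(D)^\times/k^\times$ is also free, so the characters $\chi$ separate the elements of $k(D)^\times/n$. Thus $\theta_n$ is a Steinberg retraction.

Theorem \ref{thm:main} gives a valuation $v_n$ for each $n$. As $\theta_n$ reduces to $\theta_\ell$, the uniqueness for $\theta_\ell$ shows that $v_n=v_\ell$. Put $v=v_\ell$. Then $\xi(\sigma)(u)\equiv\sigma(\bar u)$ modulo every $n$, which is the required equality. Conversely, any valuation as in the statement satisfies $\theta_\ell(u)=\bar u$ on units, so it equals $v$.
\end{proof}

\begin{cor}
Conjecture \ref{conj} holds when $k$ is uncountable. It remains true for such $k$ if $\Z_\ell$ is replaced by $\Z/\ell$.
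\end{cor}

\begin{proof}
Let $L=k(Y)$ and $K=k(X)$, and let $v$ be given by Theorem \ref{thm:abelian}. The generic fiber of $X\to Y$ is proper over $L$, so $v$ has a center on it. The residue field of the center is finitely generated and purely inseparable over $L$, hence finite over $L$.
\end{proof}

We turn to full Galois groups. For an extension $K/L$ we fix algebraic closures $\bar L\subseteq\bar K$, and write $G_K=\Aut(\bar K/K)$. As in \cite{Koe}, we study a section through the fixed field of its image. We use the standard fact that the decomposition group of a valuation maps onto the automorphism group of the residue field extension \cite[Section 5.2]{EP}.

\begin{thm}\label{thm:full}
Let $L$ be a finitely generated extension of transcendence degree at least $2$ of an uncountable field $k$, and let $K/L$ be any extension. Let $s:G_L\to G_K$ be a continuous section of the restriction map. Then there is a unique valuation $\bar v$ of $\bar K$ which is trivial on $L$, has residue field $\bar L$, and is fixed by $s(G_L)$. The restriction of $\bar v$ to $K$ is $L$-rational.
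\end{thm}

\begin{proof}
Let $K'\subseteq\bar K$ be the fixed field of $s(G_L)$. It is perfect, and restriction is an isomorphism $G_{K'}\to G_L$. Put $L_1=L\bar k$ and $K_1=K'\bar k$. Passing to the elements that fix $\bar k$ pointwise, we get an isomorphism $G_{K_1}\to G_{L_1}$.

Choose a prime $\ell$ different from the characteristic. The maps
\[
L_1^\times/\ell\to K_1^\times/\ell\qquad\text{and}\qquad H^2(L_1,\mu_\ell^{\otimes2})\to H^2(K_1,\mu_\ell^{\otimes2})
\]
are then bijective. Let $\theta:K_1^\times\to L_1^\times/\ell$ be induced by the inverse of the first one. The cup product of the Kummer classes of $x$ and $1-x$ vanishes over $K_1$. So the cup product of $\theta(x)$ and $\theta(1-x)$ vanishes over $L_1$. Up to sign, the residues of this cup product are the tame symbols \cite[Chapters 4 and 7]{GS}. Hence $\theta$ is a Steinberg retraction. Theorem \ref{thm:main}, applied over $\bar k$, gives an $L_1$-rational valuation $v_1$ of $K_1$.

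The group $G_{K'}$ acts on $K_1$ and on $L_1$, and $\theta$ is equivariant. By uniqueness, $G_{K'}$ fixes $v_1$. Write $\cO_{v_1}=L_1^i\oplus\fm$; both summands are stable under $G_{K'}$. So the residue of an element of $\cO_{v_1}\cap K'$ is fixed by $G_L$, and lies in $L^i$. Thus the restriction of $v_1$ to $K'$ has residue field $L^i$, and its restriction to $K$ is $L$-rational.

Let $\bar v$ extend $v_1$ to $\bar K$. It is trivial on $\bar L$ and has residue field $\bar L$. Its decomposition group over $K'$ maps onto $\Aut(\bar L/L^i)=G_L$, and this map is given by restriction to $\bar L$. Since $G_{K'}\to G_L$ is bijective, the decomposition group is all of $G_{K'}=s(G_L)$.

For uniqueness, let $\bar w$ be another such valuation, and let $w_1$ be its restriction to $K_1$. Since $G_{K_1}$ fixes $\bar w$, the valuation $w_1$ is henselian. The residue field of $w_1$ is fixed by the image $G_{L_1}$ of $G_{K_1}$, so it is $L_1^i$. By Hensel's lemma, every unit with residue $1$ is an $\ell$-th power in $K_1$. So $\theta(u)=\bar u$ for all $w_1$-units, and $w_1=v_1$ by Theorem \ref{thm:main}. By henselianity, $\bar w=\bar v$.
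\end{proof}

\begin{cor}\label{cor:points}
Let $L$ be as in Theorem \ref{thm:full}, and let $X$ be a smooth proper geometrically integral variety over $L$.
\begin{enumerate}
\item The map $G_{L(X)}\to G_L$ has a continuous section if and only if $X(L^i)\neq\emptyset$.
\item If $X$ is a curve and $L$ has characteristic $0$, then the image of every continuous section lies in a decomposition group of a unique point of $X(L)$.
\end{enumerate}
\end{cor}

\begin{proof}
Given a section, the center of $\bar v$ on $X$ is an $L^i$-point. Conversely, let $r=\dim X$. Local parameters at an $L^i$-point embed $L(X)$ in the Hahn series field $L^i((\Q^r))$, where $\Q^r$ is ordered lexicographically. This field is maximally valued with divisible value group, so its absolute Galois group maps isomorphically onto $G_L$. This gives a section, and proves (1).

For (2), note that the valuations of $L(X)$ which are trivial on $L$ and have residue field algebraic over $L$ correspond to the closed points of $X$. Now apply Theorem \ref{thm:full}.
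\end{proof}

\begin{exmp}\label{ex:curve}
Transcendence degree $1$ is not enough. Let $L=\C(t)$, and let $X$ be the plane curve $x^3+ty^3+t^2z^3=0$. By Tsen's theorem $G_L$ is projective, so $G_{L(X)}\to G_L$ splits. However, $X(L)=\emptyset$, because the orders of the three terms at $t=0$ are distinct modulo $3$. So Theorem \ref{thm:full} fails for this $L$. Any section induces a Steinberg retraction $L(X)^\times\to L^\times/\ell$, since the residue fields of the base curve are algebraically closed and all tame symbols are trivial. Hence Theorem \ref{thm:main} fails as well.
\end{exmp}

\end{document}
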